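\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{{\mathbb H}^3}
\newcommand{\E}{\mathbb E}
\newcommand{\SL}{\operatorname{SL}(2,\R)}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\nn}{\mathfrak n}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem*{NNTheorem}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Problem}{Problem}
\theoremstyle{remark}
\newtheorem*{Remark}{Remark}
\newtheorem*{Example}{Example}

\begin{document}

\title[Lyapunov exponents for arbitrary invariant measures]
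{Sum of Lyapunov exponents of the Hodge bundle for an arbitrary
invariant measure of the Teichm\"uller flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Flat surfaces and Lyapunov exponents}

A flat surface $S=(X,q)$ is a closed Riemann surface of genus $g$ together with a nonzero quadratic differential having at most simple poles. Flat surfaces of area one with prescribed singularities form the strata $\mathcal H_1(m_1,\dots,m_k)$ when $q=\omega^2$ for an Abelian differential $\omega$, and the strata $\mathcal Q_1(d_1,\dots,d_k)$ otherwise. The group $\SL$ acts on each stratum. Its subgroup $g_t=\operatorname{diag}(e^t,e^{-t})$ is the Teichm\"uller flow. We write $X_t$ for the Riemann surface underlying $g_tS$.

In this paper $\nu$ is a probability measure on a stratum which is invariant and ergodic under $g_t$. \emph{Nothing else is assumed about $\nu$.}

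Let $\|v\|_t$ be the Hodge norm on $X_t$ of a class $v\in H^1(X,\R)$. Its logarithmic derivative in $t$ is bounded by one~\cite{Fo}. Hence the Oseledets theorem applies and gives Lyapunov exponents $\pm\lambda_i$, where $\lambda_1\ge\dots\ge\lambda_g\ge0$.

When $q$ is not a square, it becomes one on the canonical double cover $\hat S$, of genus $\hat g$. The deck involution $\sigma$ splits $H^1(\hat S,\R)$ into eigenspaces $H^1_+\oplus H^1_-$. We denote their nonnegative exponents by $\lambda_i^+$ and $\lambda_i^-$.

\subsection{The hyperbolic $3$-manifold of a flat surface}
\label{ss:N}

Suppose that $q$ is holomorphic and $g\ge2$, and let $\Sigma$ be the underlying smooth surface. Call $S$ \emph{generic} if it has no horizontal and no vertical saddle connections. By Poincar\'e recurrence, $\nu$-almost every surface is generic. The two foliations of a generic surface define minimal filling laminations.

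\begin{NNTheorem}[W.~Thurston~\cite{Th}; J.~Brock, R.~Canary, Y.~Minsky~\cite{BCM}]
For generic $S$ there is a complete hyperbolic manifold $N_S\simeq\Sigma\times\R$ without cusps whose two ending laminations are the horizontal and the vertical laminations of $S$. It is unique up to an isometry preserving the marking.
\end{NNTheorem}

The manifold $N_S$ does not change along the Teichm\"uller flow. If $q$ is not a square, possibly has simple poles, and $\hat g\ge2$, we can apply the Theorem to $\hat S$. Then $\sigma$ acts on $N_{\hat S}$ as an orientation-preserving isometry. The quotient $O_S=N_{\hat S}/\sigma$ is an orbifold with one singular geodesic line for each odd $d_j$.

Write either of the spaces $N_S$, $O_S$ as $\Hy/\Gamma$. A loxodromic element $\gamma\in\Gamma$ has a translation length $\ell_\gamma$ and a rotation angle $\theta_\gamma$. Let $n_\gamma$ be the index of $\langle\gamma\rangle$ in its centralizer $Z(\gamma)$. In $N_S$ the loxodromic conjugacy classes are the oriented closed geodesics, and $n_\gamma$ is the multiplicity of the geodesic.

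\subsection{Densities per unit of time}

Let $x$ and $y$ be the total horizontal and vertical variations of a flat geodesic representing $\gamma^2$. The \emph{balance time} $t(\gamma)=\frac12\log(y/x)$ is the moment at which the flow makes them equal. Let $w$ be a function of a loxodromic conjugacy class which does not change along the flow. We put
$$
c(w)=\int\sum_{0\le t(\gamma)<1}w(\gamma)\ d\nu(S),
$$
where the sum runs over conjugacy classes. These densities are our substitute for the Siegel--Veech constants.

To a point $x$ of $N_S$ or $N_{\hat S}$ we assign the smallest balance time $t(x)$ of a shortest essential loop through $x$. This function descends to $O_S$. The \emph{volume} and the \emph{length of the singular locus} per unit of time are
\begin{align*}
V(\nu)&=\int\vol\{x\in\Hy/\Gamma:\ 0\le t(x)<1\}\,d\nu(S),\\
A(\nu)&=\int\operatorname{length}\{x\in\Hy/\Gamma\text{ singular}:\ 0\le t(x)<1\}\,d\nu(S).
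\end{align*}

\section{Sum of Lyapunov exponents for flow-invariant measures}
\label{s:results}

\subsection{Historical remarks}

Building on the work of M.~Kontsevich~\cite{Ko} and G.~Forni~\cite{Fo}, A.~Eskin, M.~Kontsevich and A.~Zorich~\cite{EKZ} proved that
\begin{equation}
\label{eq:EKZ}
\lambda_1+\dots+\lambda_g=\kappa+\frac{\pi^2}{3}\,c_{\mathit{area}}(\nu),
\qquad
\kappa=\frac1{24}\sum_j\frac{d_j(d_j+4)}{d_j+2},
\end{equation}
when $\nu$ is $\SL$-invariant, affine and regular. Here $d_j=2m_j$ for Abelian differentials, and $c_{\mathit{area}}>0$ is the Siegel--Veech constant counting cylinders weighted by area. Two of the three hypotheses were later shown to be automatic, by A.~Eskin and M.~Mirzakhani~\cite{EM} and by A.~Avila, C.~Matheus and J.-C.~Yoccoz~\cite{AMY}. By a theorem of J.~Chaika and A.~Eskin~\cite{CE}, the formula describes almost every direction on every surface. It has been expressed through intersection numbers for strata~\cite{CMSZ} and for orbit closures of REL zero~\cite{CGM}.

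All these results depend on the remaining hypothesis, $\SL$-invariance, because they average a Laplacian over Teichm\"uller discs. There are only countably many ergodic $\SL$-invariant measures, while the flow has a continuum of ergodic measures, and \eqref{eq:EKZ} does not extend to them. For instance, the pseudo-Anosov maps of H.~Shin~\cite{Sh} have orientable foliations and a single homological eigenvalue outside the unit disc. On the corresponding closed orbits the sum of the exponents equals $1$, whereas $\kappa>1$ for $g\ge7$.

We remove this hypothesis by passing from the determinant of the Laplacian of $S$ to the analytic torsion~\cite{RS} of $N_S$. Several ideas are borrowed. D.~Fried~\cite{Fr} expressed the torsion of a closed hyperbolic manifold through its closed geodesics. The constant $1/(6\pi)$ below is the $L^2$-torsion of $\Hy$, familiar from the work of N.~Bergeron and A.~Venkatesh~\cite{BV}. Random doubly degenerate manifolds appear in~\cite{ABB}. A link between their coexact spectrum and exponential growth in homology appears in~\cite{AAG}. Growth of volume along Teichm\"uller geodesics and random walks is studied in~\cite{KM,Vi}. The scheme of the proof is that of the Thouless formula for random operators on a strip~\cite{CS}.

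There are two difficulties. The manifolds $N_S$ usually contain arbitrarily short geodesics. Also, because of small eigenvalues, local convergence of hyperbolic manifolds does not imply convergence of the normalized torsion, as J.~Brock and N.~Dunfield~\cite{BD} showed.

\subsection{Sum of Lyapunov exponents}

Fix any smooth even function $\chi:\R\to[0,1]$ which is supported in $[-1,1]$ and equals one near the origin.

\begin{Theorem}
\label{th:1}
Let $\nu$ be any ergodic $g_t$-invariant probability measure on a stratum of Abelian differentials, or of holomorphic quadratic differentials, in genus $g\ge2$. Then
\begin{equation}
\label{eq:main}
\lambda_1+\dots+\lambda_g=\frac{V(\nu)}{6\pi}
+\lim_{R\to\infty}\int\sum_{0\le t(\gamma)<1}
\frac{\chi(\ell_\gamma/R)}{n_\gamma}\,
\Re\frac1{1-e^{\ell_\gamma+i\theta_\gamma}}\ d\nu(S),
\end{equation}
where $\gamma$ runs over the oriented closed geodesics of $N_S$. The number $V(\nu)$ is finite, the sum and the integral converge absolutely for each $R$, and the limit exists.
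\end{Theorem}

For the orbifold $O_S$, let $\eps_+$ be the trivial character of $\Gamma$, and let $\eps_-:\Gamma\to\{\pm1\}$ be the character with kernel $\pi_1(\hat S)$.

\begin{Theorem}
\label{th:2}
Let $\nu$ be any ergodic $g_t$-invariant probability measure on a stratum $\mathcal Q_1(d_1,\dots,d_k)$ of quadratic differentials with at most simple poles, where $\hat g\ge2$. Compute $V$, $A$ and $c$ in $O_S$. Then
\begin{equation}
\label{eq:main2}
\sum_i\lambda_i^\pm=\frac{V(\nu)}{6\pi}\mp\frac{A(\nu)}8
+\lim_{R\to\infty}c\left(\eps_\pm(\gamma)\,
\frac{\chi(\ell_\gamma/R)}{n_\gamma}\,
\Re\frac1{1-e^{\ell_\gamma+i\theta_\gamma}}\right).
\end{equation}
The numbers $V(\nu)$ and $A(\nu)$ are finite, and the last term converges in the same sense as in Theorem~\ref{th:1}.
\end{Theorem}

The two Theorems leave out only the strata of flat tori and of pillowcases, where the single nonnegative exponent equals one. They are proved at the end of section~\ref{s:outline}.

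\begin{Remark}
Without the cutoff, the multiples of a primitive geodesic and of its inverse contribute
$$
\log\Big|\prod_{m\ge1}\big(1-e^{-m(\ell_\gamma+i\theta_\gamma)}\big)\Big|^2
$$
to the sum in~\eqref{eq:main}. So the last term is a regularized sum of logarithms of Dedekind products. The same product occurs in the factorization formula of P.~Zograf for Schottky groups, see~\cite{MT}. We do not claim that the sum over all geodesics converges absolutely.
\end{Remark}

\begin{Example}[Closed orbits]
Let $\nu$ be carried by the closed orbit of a pseudo-Anosov map $f$ with mapping torus $M_f$. Multiply \eqref{eq:main} by the period. The left side becomes the logarithmic Mahler measure of the characteristic polynomial of $f$ on $H^1$. The first term on the right becomes $\vol(M_f)/(6\pi)$. The sum runs over the closed geodesics of $M_f$ which lie in the fiber subgroup.
\end{Example}

\subsection{The case of $\SL$-invariant measures}

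Formula~\eqref{eq:EKZ} is a special case of~\eqref{eq:main}, term by term.

\begin{Proposition}
\label{pr:SL}
If the measure in Theorem~\ref{th:1} is $\SL$-invariant, then the two terms on the right of~\eqref{eq:main} are equal to $\kappa$ and to $\frac{\pi^2}3c_{\mathit{area}}(\nu)$.
\end{Proposition}

The proof is in section~\ref{s:SL}. The value of the first term comes from known variational formulae, and we claim no novelty for it. The value of the second term then follows from Theorem~\ref{th:1} and from~\eqref{eq:EKZ}. Thus we obtain a new expression for $c_{\mathit{area}}$, but not a new proof of~\eqref{eq:EKZ}. We have not proved the analogous term-by-term statement for Theorem~\ref{th:2}. In view of~\cite[Theorem~2]{EKZ}, it amounts to the following question.

\begin{Problem}
Is $A(\nu)=\sum_{d_j\text{ odd}}1/(d_j+2)$ for every $\SL$-invariant $\nu$?
\end{Problem}

\section{Outline of proofs}
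\label{s:outline}

In this section we deduce Theorems~\ref{th:1} and~\ref{th:2} from Theorems~\ref{th:slabs}--\ref{th:small}. These are proved, one per section, in sections~\ref{s:slabs}--\ref{s:small}.

\subsection{Common setting}

For Theorem~\ref{th:1}, let $G$ be the trivial group and let $\eps=1$. For Theorem~\ref{th:2}, rename $\hat S$ as $S$, and let $G=\{1,\sigma\}$ and $\eps=\eps_\pm$. In both cases $N=N_S=\Hy/\Pi$, where $\Pi=\pi_1(\Sigma)$, and $\eps$ is a character of $G=\Gamma/\Pi$. Terms involving $\sigma$ are absent when $G$ is trivial. Let $L$ be the sum of the nonnegative exponents on the $\eps$-eigenspace $H^1_\eps$ of $H^1(\Sigma,\R)$. Put
\begin{equation}
\label{eq:w}
w_R(\gamma)=\eps(\gamma)\frac{\chi(\ell_\gamma/R)}{n_\gamma}
\Re\frac1{1-e^{\ell_\gamma+i\theta_\gamma}}
=\eps(\gamma)\frac{\chi(\ell_\gamma/R)}{n_\gamma}\cdot
\frac{e^{-\ell_\gamma}-\cos\theta_\gamma}{2(\cosh\ell_\gamma-\cos\theta_\gamma)}.
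\end{equation}
We have to prove that
\begin{equation}
\label{eq:goal}
L=\frac V{6\pi}-\eps(\sigma)\frac A8+\lim_{R\to\infty}c(w_R).
\end{equation}

None of these numbers changes when $\nu$ is replaced by an ergodic lift to a finite cover. So we work with $G$-invariant marked surfaces modulo the mapping classes of level three which commute with $G$. This group acts freely. Constants $C$, and constants in $O(\cdot)$, may depend on $\nu$ and $\chi$ but not on $S$.

\subsection{Slabs}

A \emph{collar} is a $G$-equivariant embedding $\iota:\Sigma\times[-2,2]\to N$ which is a homotopy equivalence.

\begin{Theorem}
\label{th:slabs}
There are a set $U$ with $\nu(U)>0$ and a measurable choice of collars $\iota_S$ in $N_S$, for $S\in U$, with the following properties.

{\rm(a)} The metrics induced on $\Sigma\times[-2,2]$ are $C^{10}$-close to a fixed metric. The Riemann surfaces $X$, marked by $\iota_S$, lie in a compact subset of the Teichm\"uller space.

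{\rm(b)} Every subset of $U$ of positive measure contains a cross-section of the flow, with return times $\dots<T_0=0<T_1<\dots$, such that the collars $\iota_j$ of the surfaces $g_{T_j}S$ are disjoint in $N_S$, occur in the order of their indices, and exit the two ends as $j\to\pm\infty$.
\end{Theorem}

If $\nu$ is carried by a closed orbit, we first pass in (b) to a finite cover of this orbit. Let $\E$ denote the mean over the cross-section, and let $\bar T=\E T_1<\infty$. The first return map is ergodic, so $T_n/n\to\bar T$ almost surely.

Let $F_j=\iota_j(\Sigma\times\{0\})$. The \emph{slab} $M_{i,j}$ is the part of $N$ between $F_i$ and $F_j$. It is $G$-diffeomorphic to $\Sigma\times[0,1]$, see~\cite[Theorem~8.1]{MS}. Write $M_n=M_{0,n}$ and $B_j=M_{j,j+1}$. Let $\len(M)$ be the length of the fixed set of $\sigma$ in a slab $M$.

Fix a Margulis constant $\delta_0$. We measure how thin $N$ is at $x$ by
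$$
\nn(x)=\#\{\gamma\in\Pi:\ d(x,\gamma x)<\delta_0\}\ge1 .
$$

\begin{Theorem}
\label{th:int}
The numbers $\E\int_{B_0}\nn$, $V$, $A$ and $c(|w_R|)$ are finite.
\end{Theorem}

Fix $\delta<\delta_0$ so small that no essential loop of length at most $2\delta$ meets a collar, and that each collar contains the $3\delta$-neighborhood of $\iota(\Sigma\times[-1,1])$. For loxodromic $\gamma\in\Gamma$, the convex set $\{x:d(x,\gamma x)\le\delta\}$ then projects into a single $B_j$ and misses the collars. When it is nonempty and projects into $M$, we write $\gamma\subset M$. By the ergodic theorem and Lemma~\ref{lm:transport} below, almost surely
\begin{equation}
\label{eq:birkhoff}
\frac{\vol(M_n/G)}{T_n}\to V,\qquad
\frac{\len(M_n)}{T_n}\to A,\qquad
\frac1{T_n}\sum_{\gamma\subset M_n}w_\delta(\gamma)\to c(w_\delta).
\end{equation}

\subsection{Analytic torsion of a slab}

Whenever we consider differential forms on a slab $M$, we modify its metric in the two half-collars $\Sigma\times[0,1]$ adjacent to $\partial M$. Namely, we interpolate by a fixed cutoff to a fixed $G$-invariant product metric near $\partial M$. This is a uniformly bi-Lipschitz change. The symbols $\vol$ and $\len$ still refer to the hyperbolic metric.

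For $p=0,1,2$, consider the Laplacian with absolute boundary conditions on coexact $p$-forms in the $\eps$-eigenspace of $G$. Let $m^p_M$ be the counting measure of its eigenvalues $\xi>0$, and let $D_p$ be the logarithm of its zeta-regularized determinant. The cases $p=0$ and $p=2$ are the Neumann and the Dirichlet problems for functions. Put
$$
\cT(M)=\tfrac12(D_1-D_0-D_2).
$$
Let $\|v\|_M$ be the least $L^2$-norm of a closed form in a class $v$. Let $\Reg_p(M)$ be the covolume, for this norm, of the integer lattice in $H^p_\eps(M,\R)$. It equals one if this space is zero.

We use the following consequence of the Cheeger--M\"uller theorem, in the version for manifolds with boundary and symmetry.

\begin{NNTheorem}[W.~L\"uck~\cite{Lu}]
For $G$-invariant metrics on $M=\Sigma\times[0,1]$ which are products near the boundary,
\begin{equation}
\label{eq:CM}
\cT(M)=\log\Reg_1(M)-\log\Reg_0(M)-\log\Reg_2(M)+\mathit{const},
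\end{equation}
where the constant does not depend on the metric.
\end{NNTheorem}

\subsection{Trace formula}

Put $a_0=a_2=1$, $a_1=0$, and $b_0(\theta)=b_2(\theta)=1$, $b_1(\theta)=2\cos\theta$. For an even function $H$ write $\hat H(r)=\int_\R H(u)\cos(ur)\,du$. For $a\in\{0,1\}$ and $\xi>0$ define
$$
\Psi_{a,R}(\xi)=\int_\R\big(1-\chi(u/R)\big)\,e^{-a|u|}
\cos\big(u\sqrt{\xi-a}\big)\frac{du}{|u|}.
$$
The integral is improper when $a=0$.

\begin{Lemma}
\label{lm:Psi}
The functions $\Psi_{a,R}$ are continuous on $(0,\infty)$ and tend to zero pointwise as $R\to\infty$. Uniformly in $R\ge\delta$,
$$
|\Psi_{a,R}(\xi)|\le C\big((1+\xi)^{-3}+\log^+(1/\xi)\big).
$$
Moreover, $\Psi_{0,\delta}(\xi)=\log(1/\xi)+O(1)$ as $\xi\to0$.
\end{Lemma}

\begin{proof}
We have $\Psi_{0,R}(\xi)=\psi(R\sqrt\xi)$, where $\psi(r)=\int(1-\chi(u))\cos(ur)\,du/|u|$. Near zero $\psi(r)=-2\log r+O(1)$, and integration by parts shows that $\psi$ decreases rapidly at infinity. For $a=1$ and $\xi\le1$, the integrand is at most $e^{-\xi|u|/2}/|u|$ and vanishes for $|u|\le R/C$. For $a=1$ and $\xi\ge1$, we have the Fourier transform of a function each of whose derivatives is bounded in $L^1$ and tends to zero in $L^1$ as $R\to\infty$.
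\end{proof}

For a triple of measures $m=(m^0,m^1,m^2)$ put
$$
\cS_R(m)=\frac12\sum_{p=0}^2(-1)^p\int\Psi_{a_p,R}\,dm^p .
$$

\begin{Theorem}
\label{th:trace}
{\rm(a)} For a suitable cross-section, every slab $M$ satisfies
\begin{equation}
\label{eq:slab}
\cT(M)=\frac{\vol(M/G)}{6\pi}-\eps(\sigma)\frac{\len(M)}8
+\sum_{\gamma\subset M}w_\delta(\gamma)+\cS_\delta(m_M)+O(1).
\end{equation}

{\rm(b)} There are measures $\mu^p$ on $[0,\infty)$, integrating $(1+\xi)^{-2}$, such that for every continuous $h=O((1+\xi)^{-3})$
$$
\frac1{n\bar T}\int h\,dm^p_{M_n}\to\int h\,d\mu^p
$$
almost surely and in $L^1$. If $H\in C_c^\infty(\R)$ is even and vanishes near zero, then
\begin{equation}
\label{eq:dos}
\int\hat H\big(\sqrt{\xi-a_p}\big)\,d\mu^p(\xi)=
c\left(\frac{\eps(\gamma)\,\ell_\gamma}{n_\gamma}\cdot
\frac{b_p(\theta_\gamma)H(\ell_\gamma)}{2(\cosh\ell_\gamma-\cos\theta_\gamma)}\right).
\end{equation}
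\end{Theorem}

\subsection{Growth of the torsion and small eigenvalues}

The next statement plays the role which the Kontsevich--Forni formula plays in~\cite{EKZ}.

\begin{Theorem}
\label{th:growth}
Almost surely $\cT(M_n)/T_n\to L$.
\end{Theorem}

The functions $\Psi_{a,\delta}$ are unbounded at zero, so Theorem~\ref{th:trace}(b) does not apply to them. The following statement says that small eigenvalues nevertheless do no harm.

\begin{Theorem}
\label{th:small}
The measures $\mu^p$ have no atom at zero and integrate $\log^+(1/\xi)$. Moreover, $\cS_\delta(m_{M_n})/T_n\to\cS_\delta(\mu)$ in probability.
\end{Theorem}

\begin{proof}[Proof of Theorems~\ref{th:1} and~\ref{th:2}]
The finiteness statements are in Theorem~\ref{th:int}. Divide \eqref{eq:slab} for $M=M_n$ by $T_n$, and apply \eqref{eq:birkhoff} and Theorems~\ref{th:growth} and~\ref{th:small}. We get
$$
L=\frac V{6\pi}-\eps(\sigma)\frac A8+c(w_\delta)+\cS_\delta(\mu).
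$$
Now $\Psi_{a,\delta}(\xi)-\Psi_{a,R}(\xi)=\hat H(\sqrt{\xi-a})$ for
$$
H(u)=\big(\chi(u/R)-\chi(u/\delta)\big)e^{-a|u|}/|u|.
$$
By \eqref{eq:dos} and \eqref{eq:w}, this gives $\cS_\delta(\mu)-\cS_R(\mu)=c(w_R)-c(w_\delta)$. Therefore
$$
L=\frac V{6\pi}-\eps(\sigma)\frac A8+c(w_R)+\cS_R(\mu)
\qquad\text{for all }R\ge\delta .
$$
By Lemma~\ref{lm:Psi}, Theorem~\ref{th:small} and dominated convergence, $\cS_R(\mu)\to0$ as $R\to\infty$. This proves~\eqref{eq:goal}.
\end{proof}

\section{Cutting the $3$-manifold into slabs}
\label{s:slabs}

\subsection{Mass transport}

Let $(\Omega_S,m_S)$ be a measurable family of measure spaces which is equivariant under changes of marking and constant along the flow. A \emph{clock} is an equivariant measurable function $\Omega_S\to\R$ which decreases by $s$ when $S$ is replaced by $g_sS$. The balance time is a clock.

\begin{Lemma}
\label{lm:transport}
The number $\int m_S\{0\le t<1\}\,d\nu$ is the same for all clocks $t$. If $t$ takes values in the set of return times, this number equals $\E\,m_S\{t=0\}/\bar T$.
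\end{Lemma}

\begin{proof}
For two clocks $t,t'$, the invariance of $\nu$ gives
$$
\int m_S\{t\in[0,1),\ t'-k\in[0,1)\}\,d\nu=\int m_S\{t+k\in[0,1),\ t'\in[0,1)\}\,d\nu .
$$
Sum over $k\in\Z$. The second claim is the description of $\nu$ as a suspension measure.
\end{proof}

We use the Lemma to compare the balance time with the clock equal to $T_j$ on $B_j$. For example, let $k(x,\gamma)\ge0$ be a measurable function of a point and an isometry of $\Hy$, invariant under the isometry group. Unfolding the sum, we get
\begin{equation}
\label{eq:unfold}
\frac1{\bar T}\,\E\int_{B_0/G}\sum_{\gamma\in\Gamma\text{ loxodromic}}k(x,\gamma)\,dx
=c\left(\int_{\Hy/Z(\gamma)}k(x,\gamma)\,dx\right).
\end{equation}
The elliptic elements of $\Gamma$ are half-turns. Their contribution to the analogous sum is $A/2$ times the integral of $k$ per unit length of the axis. To see this, use as a clock the time of the projection of $x$ to the axis. Both identities extend to signed $k$, and to $\eps k$, when they are finite for $|k|$.

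\subsection{Strong convergence}

Let $Q(X,Y)$ be the quasi-Fuchsian manifold with conformal boundaries $X$ and $Y$, and let $K(X,Y)$ be its convex core.

\begin{Lemma}
\label{lm:strong}
Let $S$ be generic. Then $Q(X_a,X_b)\to N_S$ strongly as $a\to-\infty$ and $b\to+\infty$. Also $N_{S'}\to N_S$ strongly when a generic surface $S'$ tends to $S$.
\end{Lemma}

\begin{proof}
In both cases the lengths of the horizontal and of the vertical measured laminations in the approximating manifolds tend to zero. In the second case they vanish. In the first case their extremal lengths on $X_a$ and on $X_b$ are constant multiples of $e^{2a}$ and of $e^{-2b}$, and the Bers inequality applies.

By the double limit theorem~\cite{Th}, every subsequence has an algebraically convergent subsequence. By continuity of length~\cite{Br}, the two laminations of $S$ are not realizable in the limit. Since they fill, they are its ending laminations and there are no parabolics. By~\cite{BCM} the limit is $N_S$. An algebraic limit which is doubly degenerate and has no parabolics is a strong limit~\cite{Ca}.
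\end{proof}

\subsection{Proof of Theorem~\ref{th:slabs}}

Choose a generic surface $S_0$ in the support of $\nu$. The manifold $N_{S_0}\simeq\Sigma\times\R$ contains a collar. When $G$ is nontrivial, we get it by compressing an invariant surface which separates the ends, using the equivariant loop theorem~\cite{MY}. The essential components of the result are parallel copies of $\Sigma$. Each of them is invariant, because $\sigma$ preserves the ends.

Lift this collar to a $\Gamma$-equivariant map to $\Hy$. Using a partition of unity, deform the lift together with the representation of $\Gamma$, continuously in the $C^\infty$-topology. By Lemma~\ref{lm:strong}, the deformed map descends to an embedding $\iota_S$ for all generic $S$ in a small neighborhood of $S_0$. Let $U$ be the set of these $S$. This proves (a).

Every $t$ with $g_tS\in U$ now gives a collar $C_t\subset N_S$ of bounded diameter. A fixed simple closed curve of $\Sigma$ gives a curve $\alpha_t\subset C_t$ which has bounded length both in $N_S$ and in $g_tS$. Its intersection number with the vertical foliation of $S$ is $O(e^{-t})$. Hence, as $t\to+\infty$, the curves $\alpha_t$ converge to the vertical ending lamination, and their geodesic representatives exit the corresponding end~\cite{Bo}. The curve $\alpha_t$ lies at bounded distance from its geodesic representative or from the Margulis tube of the latter. Only finitely many tubes meet a compact set. So $C_t$ exits the same end. Similarly, $C_t$ exits the other end as $t\to-\infty$.

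Thus for $S\in U$ there is a finite $\tau(S)$ such that all $C_t$ with $t>\tau(S)$ lie strictly beyond $C_0$. Given a subset of $U$ of positive measure, shrink it so that $\tau\le\tau_0$ on it. If $\nu$ is not periodic, the Rokhlin lemma gives a cross-section in this subset with return times greater than $\tau_0$. If $\nu$ is periodic, take one point in a cover of the orbit whose period exceeds $\tau_0$. This proves (b).
\qed

\section{Volume and Margulis tubes}
\label{s:tubes}

In this section we prove Theorem~\ref{th:int}.

\subsection{Finiteness of the volume}

\begin{Lemma}
\label{lm:fatou}
One has
$$
|G|\,V\le\liminf_{T\to\infty}\frac1T\int\vol K(X_0,X_T)\,d\nu<\infty .
$$
\end{Lemma}

\begin{proof}
The right side is finite because $\vol K(X_0,X_T)\le C(1+T)$, see~\cite{KM}. Define $t(x)$ on $Q(X_a,X_b)$ by the same rule as on $N_S$, and put
$$
v(S;a,b)=\vol\{x\in K(X_a,X_b):\ 0\le t(x)<1\}.
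$$
Outside a locally finite union of proper analytic subsets of $N_S$, the shortest loop through a point is unique up to inversion. At such points $t(x)$ is locally constant and is stable under strong convergence. The limit set of $N_S$ is the whole sphere, so the convex hulls of the approximating groups exhaust $\Hy$. By Lemma~\ref{lm:strong},
$$
\liminf_{a\to-\infty,\ b\to+\infty}v(S;a,b)\ge\vol\{x\in N_S:\ 0\le t(x)<1\}.
$$
On the other hand, $\sum_{0\le j<T}v(g_jS;-j,T-j)\le\vol K(X_0,X_T)$. Integrate this inequality and apply the Fatou lemma.
\end{proof}

\subsection{Very short geodesics}

Call a primitive closed geodesic $\gamma$ of $N$ \emph{very short} if its length $\ell$ is less than a sufficiently small constant $\ell_*$. Let $\theta\in(-\pi,\pi]$ be its rotation angle. Let $v_\gamma$ be the volume of its tube, that is, of the component of $\{\nn>1\}$ containing it.

\begin{Lemma}
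\label{lm:tube}
For a very short geodesic, $v_\gamma\ge1/C$ and $\ell/|\ell+i\theta|^2\le Cv_\gamma$. The integral of $\nn$ over its tube is at most $C(v_\gamma+\log(1/\ell))$.
\end{Lemma}

\begin{proof}
An isometry with complex length $\ell+i\theta$ moves a point at distance $r$ from its axis by a distance $d$ given by
\begin{equation}
\label{eq:disp}
\cosh d=\cosh\ell+(\cosh\ell-\cos\theta)\sinh^2r .
\end{equation}
A tube of radius $r$ has volume $\pi\ell\sinh^2r$. So for $k\ne0$ the set where $d(x,\gamma^kx)<\delta_0$ has volume
$$
v_k=\pi\ell\,\frac{(\cosh\delta_0-\cosh k\ell)_+}{\cosh k\ell-\cos k\theta}\le v_\gamma .
$$
For $|k\ell|<\delta_0$ the denominator is comparable to $|z_k|^2$, where $z_k$ is $k(\ell+i\theta)$ with its imaginary part reduced to $(-\pi,\pi]$.

The numbers $z_k$ lie in the lattice $\Z(\ell+i\theta)+2\pi i\Z$, which has covolume $2\pi\ell$. A shortest vector $z_*$ of this lattice has length $O(\sqrt\ell)$. Hence it is one of the $z_k$ with $|k\ell|<\delta_0/2$, and $\ell/|z_*|^2\le Cv_\gamma$. The first two claims follow.

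The integral of $\nn-1$ over the tube is $\sum_{k\ne0}v_k$. This is at most $C\sum\ell/|z|^2$, summed over nonzero lattice vectors of bounded length. The multiples of $z_*$ contribute $O(\ell/|z_*|^2)=O(v_\gamma)$. The other vectors have length at least $2\pi\ell/|z_*|\ge\sqrt\ell/C$, and $O(r^2/\ell)$ of them have length at most $r$. Summing over dyadic ranges, we see that they contribute $O(\log(1/\ell))$.
\end{proof}

\begin{Lemma}
\label{lm:log}
The sum of $v_\gamma+\log(1/\ell_\gamma)$ over the very short geodesics of $N$ has finite density.
\end{Lemma}

\begin{proof}
The tubes are disjoint, so $v_\gamma$ has finite density by Lemmas~\ref{lm:transport} and~\ref{lm:fatou}.

We use the Length Bound Theorem of~\cite{BCM}, together with~\cite[\S9]{Mi}, in the following form. A very short geodesic is homotopic to a simple curve. The point $z=2\pi i/(\ell+i\theta)$ of the upper half-plane lies at bounded hyperbolic distance from a point $z'$ with $\Im z'\ge1$ and $|\Re z'|\le d_\gamma+C$. Here $d_\gamma$ is the relative twisting of the two ending laminations around $\gamma$.

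By Lemma~\ref{lm:tube}, $1/C\le\Im z\le Cv_\gamma$. Hence $|z|\le C(v_\gamma+d_\gamma)$. Since $\ell=2\pi\Im z/|z|^2$, we get
$$
\log(1/\ell)\le Cv_\gamma+2\log^+d_\gamma .
$$

Let $\Mod_\gamma$ be the modulus of the flat cylinder of $\gamma$ at the balance time, or zero if there is no cylinder. In the annular cover of $\gamma$, a horizontal and a vertical leaf meet at most $2\Mod_\gamma+1$ times inside the cylinder. They meet boundedly many times outside it, see~\cite[\S4]{Ra} and~\cite[\S5]{CRS}. Thus $d_\gamma\le C(1+\Mod_\gamma)$, and
$$
\log(1/\ell)\le Cv_\gamma+2\log^+\Mod_\gamma .
$$

At time $t$ the modulus of the cylinder is $\Mod_\gamma/\cosh(2t-2t(\gamma))$. It exceeds one during an interval of length at least $\log^+\Mod_\gamma$. Two cylinders of modulus greater than one cannot cross, so at any moment their number is bounded in terms of $\Sigma$. Apply Lemma~\ref{lm:transport} to the disjoint union of these intervals, with the clocks $t$ and $t(\gamma)$. It shows that $\log^+\Mod_\gamma$ has finite density.
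\end{proof}

\subsection{Proof of Theorem~\ref{th:int}}

Outside the tubes of very short geodesics we have $\nn\le1+2\delta_0/\ell_*$. So the three Lemmas above, together with Lemma~\ref{lm:transport}, give $V<\infty$ and $\E\int_{B_0}\nn<\infty$.

Covering a ball of radius $R$ by balls of radius $\delta_0/2$, we get
\begin{equation}
\label{eq:count}
\#\{\gamma\in\Gamma:\ d(x,\gamma x)\le R\}\le C_R\,\nn(x).
\end{equation}
Apply \eqref{eq:unfold} and its elliptic analogue to the characteristic function of the set $d(x,\gamma x)\le R+1$. We obtain $A<\infty$. In view of~\eqref{eq:disp}, we also obtain that
$$
u(\gamma)=\frac{\ell_\gamma}{n_\gamma(\cosh\ell_\gamma-\cos\theta_\gamma)},
\qquad\text{restricted to }\ell_\gamma\le R,
$$
has finite density. By~\eqref{eq:w}, for $\ell_\gamma\le R$,
$$
|w_R(\gamma)|\le\frac1{2n_\gamma}
\left|1-\frac{\sinh\ell_\gamma}{\cosh\ell_\gamma-\cos\theta_\gamma}\right|
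\le\frac1{2n_\gamma}+C_R\,u(\gamma).
$$
If $\ell_\gamma\ge\ell_*/2$, then also $1/n_\gamma\le C_R\,u(\gamma)$. Otherwise $\gamma$ shares its axis with a very short geodesic of $N$, of some length $\ell$. For a given axis, $\ell_\gamma$ is a multiple of $\ell/2$, each multiple occurs at most four times, and $n_\gamma\ge\ell_\gamma/\ell$. So the sum of these $1/n_\gamma$ is $O(\log(1/\ell))$. By Lemma~\ref{lm:log}, $c(|w_R|)<\infty$.
\qed

\section{Trace formula on a slab}
\label{s:trace}

In this section we prove Theorem~\ref{th:trace}.

\subsection{Local kernels}

Let $H$ be smooth, even and supported in $[-R,R]$, and let $h(\xi)=\hat H(\sqrt{\xi-a_p})$. For $p=0,2$, let $k_p(x,\gamma)$ be the kernel of $h(\Delta)$ on functions on $\Hy$, evaluated at $(x,\gamma x)$. For $p=1$, let it be the trace of the kernel of $h(\Delta)$ on $1$-forms at $(x,\gamma x)$, composed with $\gamma^*$, minus the kernel of $h(\Delta)$ on functions. These functions are bounded. By finite propagation speed they vanish when $d(x,\gamma x)>R$.

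We use the orbital integrals from the Selberg trace formula, see~\cite{Fr} and~\cite[Theorem~4]{LL}. For the identity,
\begin{equation}
\label{eq:id}
k_0(x,1)=k_2(x,1)=-\frac{H''(0)}{2\pi},\qquad
k_1(x,1)=\frac{H(0)-H''(0)}\pi .
\end{equation}
For $\gamma$ of complex length $\ell+i\theta$, the integral of $k_p(x,\gamma)$ per unit length of the axis equals
\begin{equation}
\label{eq:orb}
\frac{b_p(\theta)H(\ell)}{2(\cosh\ell-\cos\theta)} .
\end{equation}
By continuity, this also holds for a half-turn, where $\ell=0$ and $\theta=\pi$.

Let $\alpha$ be a form in the domain of the Laplacian of a slab $M$. Then
$$
|\alpha(x)|^2\le C\nn(x)\|(1+\Delta)\alpha\|^2 .
$$
Near $\partial M$ this is the usual elliptic estimate, which is uniform by Theorem~\ref{th:slabs}(a). Elsewhere we apply the elliptic estimate in a ball of fixed small radius in $\Hy$, which covers its image at most $\nn(x)$ times. Consequently, orthonormal eigenforms $\alpha_j$ with eigenvalues $\xi_j$ satisfy
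\begin{equation}
\label{eq:weyl}
\sum_j\frac{|\alpha_j(x)|^2}{(1+\xi_j)^2}\le C\nn(x),
\qquad\text{and so}\qquad
\int\frac{dm^p_M}{(1+\xi)^2}\le C\int_M\nn .
\end{equation}

\subsection{Proof of part (b)}

Up to a fixed multiple of $h(0)$, the number $\int h\,dm^p_M$ is a trace of $h(\Delta)$ on the $\eps$-eigenspace. For $p=0,2$ it is the trace on functions, and for $p=1$ it is the trace on $1$-forms minus the trace on functions. Write it as an integral over $M/G$. At distance greater than $R$ from the modified half-collars, the integrand equals $\sum_\gamma\eps(\gamma)k_p(x,\gamma)$, by finite propagation speed.

At the remaining points both expressions are $O_H(\nn(x))$, by \eqref{eq:weyl} and~\eqref{eq:count}. These points lie in two balls of bounded radius $r$. The integral of $\nn$ over such a ball is at most the volume of a ball of radius $r+\delta_0$ in $\Hy$. Hence
$$
\int h\,dm^p_M=\int_{M/G}\sum_{\gamma\in\Gamma}\eps(\gamma)k_p(x,\gamma)\,dx+O_H(1).
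$$

By Theorem~\ref{th:int} and the ergodic theorem, $\frac1n\int h\,dm^p_{M_n}$ converges almost surely and in $L^1$ to a constant. The functions $(1+\xi)^2h$ form a subalgebra of $C_0[0,\infty)$, which is dense by the Stone--Weierstrass theorem. Together with~\eqref{eq:weyl}, this gives the measures $\mu^p$ and the convergence.

If $H$ vanishes near zero, then the identity and the half-turns contribute nothing, by \eqref{eq:id} and~\eqref{eq:orb}. So \eqref{eq:dos} follows from \eqref{eq:unfold} and~\eqref{eq:orb}.
\qed

\subsection{Proof of part (a)}

Define the regularized integral
$$
I[f]=\frac d{ds}\Big|_{s=0}\frac1{\Gamma(s)}\int_0^1t^{s-1}f(t)\,dt
+\int_1^\infty f(t)\frac{dt}t ,
$$
where $\Gamma(s)$ is the Gamma function. Then $-D_p=I\big[\int e^{-t\xi}dm^p_M\big]$. For $\beta=\frac12$ or $\frac32$ we have $I[t^{-\beta}]=0$ and $I[e^{-t}t^{-\beta}]=\Gamma(-\beta)$.

Let $a=a_p$ and $H_t(u)=(4\pi t)^{-1/2}e^{-at-u^2/4t}$. Then
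$$
e^{-t\xi}=\hat H_t(\sqrt{\xi-a}),\qquad
\int_0^\infty H_t(u)\frac{dt}t=\frac{e^{-a|u|}}{|u|}.
$$
Split $H_t$ into the near part $\chi(u/\delta)H_t$ and the far part $(1-\chi(u/\delta))H_t$.

\emph{The far part.} For every $k$, its transform is $O(t^k(1+\xi)^{-k})$ for $t\le1$, and equals $e^{-t\xi}+O(t^{-1/2}(1+\xi)^{-k})$ for $t\ge1$. So we may integrate in $t$ eigenvalue by eigenvalue. Exchange the integrals in $t$ and $u$, after one integration by parts in $u$ if $a=0$. We find that the far part contributes $\int\Psi_{a,\delta}\,dm^p_M$ to $-D_p$. Thus it contributes $\cS_\delta(m_M)$ to $\cT(M)$.

\emph{The near part.} Its kernel has range $\delta$. For loxodromic $\gamma$, the support of $k_p(\cdot,\gamma)$ misses the collars, so its orbital integral is taken either entirely or not at all. The trace of the near part is therefore the sum of the following terms:
\begin{itemize}
\item $\vol(M/G)$ times the expression~\eqref{eq:id};
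\item $\eps(\sigma)\len(M)/2$ times the expression \eqref{eq:orb} for a half-turn;
\item for each $\gamma\subset M$, the number $\eps(\gamma)\ell_\gamma/n_\gamma$ times the expression~\eqref{eq:orb};
\item two boundary corrections, each determined by the metric of the collar at one component of $\partial M$;
\item a correction for harmonic forms, which does not depend on $M$.
\end{itemize}

Each correction is $O(t^{-1/2})$ as $t\to\infty$. By the local expansion of the heat kernel, it has an expansion in powers of $t^{1/2}$ as $t\to0$. So $I$ assigns to each boundary correction a finite measurable function on $U$. Choose the cross-section in a subset of $U$ on which these functions are bounded. Then the corrections contribute $O(1)$.

It remains to apply $I$ to the first three items. For $p=1$, the first two are combinations of $t^{-1/2}$ and $t^{-3/2}$, and give zero. For $p=0,2$ they give
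$$
\vol(M/G)\frac{\Gamma(-3/2)}{(4\pi)^{3/2}}=\frac{\vol(M/G)}{6\pi},
\qquad
\eps(\sigma)\frac{\len(M)}8\cdot\frac{\Gamma(-1/2)}{(4\pi)^{1/2}}
=-\eps(\sigma)\frac{\len(M)}8 .
$$
A class $\gamma\subset M$ contributes to $-D_p$ the number
$$
\eps(\gamma)\frac{\chi(\ell_\gamma/\delta)}{n_\gamma}\cdot
\frac{b_p(\theta_\gamma)e^{-a_p\ell_\gamma}}{2(\cosh\ell_\gamma-\cos\theta_\gamma)} .
$$
Since $\cT=\frac12\sum_p(-1)^p(-D_p)$, it contributes $w_\delta(\gamma)$ to $\cT(M)$. This proves~\eqref{eq:slab}.
\qed

\section{Torsion and Lyapunov exponents}
\label{s:growth}

\subsection{The spectrum on functions}

\begin{Lemma}
\label{lm:functions}
Let $M$ be a slab and let $v=2+\vol M$. For $\xi\le1/C$,
$$
m^0_M(0,\xi]\le Cv\sqrt\xi,\qquad m^2_M(0,\xi]\le1+Cv\sqrt\xi .
$$
The least Dirichlet eigenvalue is at least $v^{-3}/C$. Moreover, $\log\Reg_0(M)$ and $\log\Reg_2(M)$ are $O(\log v)$.
\end{Lemma}

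\begin{proof}
We may ignore $G$. Consider the components of the $\delta$-thin part which are tubes of radius at least $2$. They miss the collars. Decrease their radii by one and remove them from $M$. The remainder $M'$ is connected, and its injectivity radius is bounded from below.

The radial density $\varrho=\sinh r\cosh r$ of a tube satisfies $\varrho'\ge2\varrho$. If $f$ vanishes on the boundary of the tube, then
$$
\int f^2\varrho\,dr\le\frac12\int f^2\varrho'\,dr=-\int ff'\varrho\,dr,
$$
so that $\|f\|\le\|df\|$ on the tube. Using a cutoff in the outer shells of the tubes, we get for any $f$
$$
\int_Mf^2\le C\int_M|df|^2+C\int_{M'}f^2 .
$$

Take a net in $M'$ with a fixed small mesh, and join nearby points. This gives a connected graph of bounded degree with $J\le Cv$ vertices. Let $1\le k\le J$. From a rooted spanning tree, repeatedly cut off a minimal branch with more than $J/k$ vertices. This divides the graph into at most $k$ connected pieces, each with $O(J/k)$ vertices.

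Assign to each vertex the mean of $f$ over a small ball around it, and require these means to have sum zero on every piece. The Poincar\'e constant of a connected graph is at most the square of the number of its vertices. Combining this with the Poincar\'e inequalities in the balls, we get $\|f\|^2\le C(J/k)^2\|df\|^2$ on a subspace of codimension at most $k$. Hence the $k$-th nonzero Neumann eigenvalue is at least $\min(1,k/v)^2/C$. This gives the bound for $m^0_M$. The bound for $m^2_M$ follows, because the Dirichlet eigenvalues dominate the Neumann eigenvalues, the zero one included.

Let $\bar f$ be the mean of $f$ over $M$. The case $k=1$ gives $\|f-\bar f\|\le Cv\|df\|$. If $f$ equals a constant $f_0$ on one boundary component, then the norm of $f-f_0$ on the adjacent half-collar is at most $C\|df\|$. So $|\bar f-f_0|\le Cv\|df\|$. This gives the bound for the least Dirichlet eigenvalue.

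It also shows that the capacity between the two boundary components is at least $v^{-2}/C$. A test function supported in a half-collar shows that the capacity is at most $C$. For trivial $\eps$, the number $\Reg_2^2$ is the inverse of this capacity, and $\Reg_0^2$ is comparable to $\vol M$. For nontrivial $\eps$ both equal one.
\end{proof}

\subsection{Proof of Theorem~\ref{th:growth}}

For $v\in H^1_\eps$ we claim that
\begin{equation}
\label{eq:glue}
\|v\|_{T_j}\le C\|v\|_{B_j},\qquad
\frac1C\sum_{0\le j<n}\|v\|^2_{B_j}\le\|v\|^2_{M_n}\le C\sum_{0\le j<n}\|v\|^2_{B_j}.
\end{equation}
The first inequality follows by restriction to a half-collar and from Theorem~\ref{th:slabs}(a). The second follows by restriction to the $B_j$.

For the third, let $\alpha$ be the harmonic representative of $v$ on $B_j$. On a half-collar adjacent to $F_i$, where $i=j$ or $j+1$, write $\alpha=\beta_i+df$. Here $\beta_i$ is the pullback of the harmonic representative of $\iota_i^*v$ for a fixed $G$-invariant metric on $\Sigma$, and $f$ has mean zero. Then $\|f\|_{H^1}\le C\|\alpha\|$. Subtract $d(\varphi f)$ from $\alpha$, where $\varphi$ is a fixed cutoff equal to one near $F_i$. The resulting forms on the $B_j$ agree near the surfaces $F_i$, and glue to a closed form on $M_n$ with the required norm. This proves~\eqref{eq:glue}.

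The covolume of the integer lattice of $H^1_\eps$ in the Hodge norm is its symplectic covolume, which is constant. Diagonalize the two norms in the first inequality of~\eqref{eq:glue} simultaneously. We obtain
\begin{equation}
\label{eq:block}
\Reg_1(B_j)\ge1/C,\qquad\|v\|_{B_j}\le C\Reg_1(B_j)\,\|v\|_{T_j}.
\end{equation}

We next show that $\log\Reg_1(B_0)$ is integrable. By Lemma~\ref{lm:Psi}, we have $-\Psi_{0,\delta}\le C(1+\xi)^{-2}$. Together with \eqref{eq:weyl} and Lemma~\ref{lm:functions}, this gives the upper bound $\cS_\delta(m_{B_0})\le C+C\int_{B_0}\nn$. Now \eqref{eq:CM} and \eqref{eq:slab} yield
$$
\log\Reg_1(B_0)\le C+C\int_{B_0}\nn+\len(B_0)+\sum_{\gamma\subset B_0}|w_\delta(\gamma)|.
$$
The right side is integrable by Theorem~\ref{th:int}. Hence $\max_{j<n}\log\Reg_1(B_j)=o(n)$ almost surely. By \eqref{eq:glue} and~\eqref{eq:block}, uniformly in $v$,
$$
\|v\|^2_{M_n}=e^{o(n)}\sum_{0\le j<n}\|v\|^2_{T_j}.
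$$

Let $\Lambda_i$ be all the exponents on $H^1_\eps$, of both signs. In coordinates adapted to the Oseledets splitting, $\|v\|^2_t=e^{o(t)}\sum_ie^{2\Lambda_it}v_i^2$ uniformly in $v$. Therefore
$$
\|v\|^2_{M_n}=e^{o(n)}\sum_ie^{2\max(\Lambda_i,0)T_n}v_i^2 ,
$$
and $\log\Reg_1(M_n)=LT_n+o(n)$. Since $\vol M_n=O(n)$ almost surely, the Theorem follows from \eqref{eq:CM} and Lemma~\ref{lm:functions}.
\qed

\section{Small eigenvalues}
\label{s:small}

We have no analogue of Lemma~\ref{lm:functions} for $1$-forms. Instead we show that the limit measure controls every finite slab, at all scales at once.

\begin{Lemma}
\label{lm:dominate}
For all $n\ge1$ and all $\xi>0$,
$$
\frac1n\,\E\,m^1_{M_n}(0,\xi]\le2\bar T\,\mu^1[0,C\xi].
$$
\end{Lemma}

\begin{proof}
We use the minimax principle for the operator which takes an exact $2$-form to its primitive of least norm. It says that $m^1_M(0,\xi]$ is the largest dimension of a space of exact square-integrable $2$-forms $\eta$ in the $\eps$-eigenspace such that
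\begin{equation}
\label{eq:minimax}
\|\alpha\|^2\ge\|\eta\|^2/\xi\qquad\text{whenever }d\alpha=\eta .
\end{equation}
No boundary conditions are imposed on $\alpha$ or on $\eta$.

An exact $2$-form $\eta$ on a slab extends across each boundary component as follows. On the inner half-collar take the primitive $\beta$ of least norm. By Theorem~\ref{th:slabs}(a), $\|\beta\|\le C\|\eta\|$. Extend $\beta$ to the outer half-collar by reflection, and extend $\eta$ there by $d(\varphi\beta)$. Here $\varphi$ is a fixed cutoff which equals one near the slab and vanishes near the end of the collar. The extension $\tilde\eta$ is closed, depends linearly and equivariantly on $\eta$, and satisfies $\|\tilde\eta\|\le C\|\eta\|$. It is exact on any larger slab, because an inclusion of slabs is a homotopy equivalence.

Consider the slabs $M^i=M_{2in,(2i+1)n}$, where $0\le i<k$, inside $M_{2kn}$. Let $\eta_i$ satisfy \eqref{eq:minimax} on $M^i$. The forms $\tilde\eta_i$ have disjoint supports. A primitive $\alpha$ of $\eta=\sum\tilde\eta_i$ on $M_{2kn}$ restricts to a primitive of $\eta_i$ on $M^i$. Hence $\|\alpha\|^2\ge\|\eta\|^2/(C\xi)$, and so
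$$
\sum_{i<k}m^1_{M^i}(0,\xi]\le m^1_{M_{2kn}}(0,C\xi].
$$
Take the mean, divide by $kn$, and let $k\to\infty$, using Theorem~\ref{th:trace}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:small}]
Let first $p=0$ or $2$. Lemma~\ref{lm:functions} gives $\mu^p[0,\xi]\le C\sqrt\xi$ for small $\xi$. It also shows that, almost surely, the interval $(0,\eta]$ contributes at most $C\sqrt\eta\log(1/\eta)+o(1)$ to $\frac1{T_n}\int|\Psi_{1,\delta}|\,dm^p_{M_n}$ as $n\to\infty$. So the statements concerning $p=0,2$ follow from Theorem~\ref{th:trace}(b).

Now consider \eqref{eq:slab} for $M=M_n$, divided by $T_n$. By the above, by \eqref{eq:birkhoff} and by Theorem~\ref{th:growth}, every term except the one containing $m^1_{M_n}$ converges almost surely. Hence $\frac1{T_n}\int\Psi_{0,\delta}\,dm^1_{M_n}$ is almost surely bounded. For $K>0$, the function $\min(\Psi_{0,\delta},K)$ is continuous on $[0,\infty)$ and equals $K$ at zero. By Theorem~\ref{th:trace}(b), its integral against $\mu^1$ is bounded from above independently of $K$. So $\mu^1$ has no atom at zero and integrates $\log^+(1/\xi)$.

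Finally, let $\eta<1$. The function equal to $1+\log(1/\xi)$ on $(0,\eta]$ and to zero elsewhere is nonincreasing. By Lemmas~\ref{lm:Psi} and~\ref{lm:dominate},
$$
\frac1n\,\E\int_{(0,\eta]}|\Psi_{0,\delta}|\,dm^1_{M_n}
\le C\int_{[0,C\eta]}\Big(1+\log\frac C\xi\Big)d\mu^1(\xi).
$$
The right side does not depend on $n$ and tends to zero with $\eta$. Together with Theorem~\ref{th:trace}(b), this proves the convergence for $p=1$.
\end{proof}

This completes the proof of Theorems~\ref{th:1} and~\ref{th:2}.

\section{Comparison with the $\SL$-invariant formula}
\label{s:SL}

In this section $G$ is trivial. Let $V_{\mathit{ren}}(X,Y)$ be the renormalized volume of $Q(X,Y)$. It differs from $\vol K(X,Y)$ by a bounded amount, and it is Lipschitz in each variable for the Teichm\"uller metric~\cite{Sc,KM}.

\subsection{Volumes of convex cores}

\begin{Lemma}
\label{lm:core}
For any $\nu$ one has $\frac1T\int V_{\mathit{ren}}(X_0,X_T)\,d\nu\to V$ as $T\to\infty$.
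\end{Lemma}

\begin{proof}
The lower bound is Lemma~\ref{lm:fatou}. For the upper bound we use the barycenter map of G.~Besson, G.~Courtois and S.~Gallot~\cite{BCG}, whose method is also used in~\cite{Vi}.

Let $\rho$ be the holonomy of $Q=Q(X_0,X_{T_n})$, and let $K$ be the convex core of $Q$. The nearest point retraction from the conformal boundary to $\partial K$ is uniformly Lipschitz~\cite{EpM}. For $j=0,n$ it gives a uniformly Lipschitz map $f_j$ of $\Sigma$ onto a component of $\partial K$, marked in the same way as $\iota_j$. Let $o_j,o_j'\in\Hy$ be the images of a base point under corresponding lifts of $\iota_j$ and $f_j$. Fix $s>2$, and for $x\in\Hy$ define a finite measure on the sphere at infinity by
$$
\beta_x=\sum_{j\in\{0,n\}}\sum_{\gamma\in\Pi}
\big(\cosh d(x,\gamma o_j)\big)^{-s}\operatorname{vis}\big(\rho(\gamma)o_j'\big).
$$
Here $\operatorname{vis}(y)$ is the visual probability measure of $y$. The barycenter of $\beta_x$ defines a smooth map $\Phi:N\to Q$.

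Let $P$ be the $\beta_x$-mean of $dB\otimes dB$ at $\Phi(x)$, where $B$ runs over Busemann functions. Differentiate the equation of the barycenter and apply the Cauchy--Schwarz inequality. This gives
$$
|\langle(1-P)\,d\Phi(u),u'\rangle|\le s\langle Pu',u'\rangle^{1/2}\langle P'u,u\rangle^{1/2}
$$
for some $P'\ge0$ of trace at most one. By the matrix inequality of~\cite{BCG},
$$
|\operatorname{Jac}\Phi|\le\frac{s^3}{3^{3/2}}\cdot\frac{\sqrt{\det P}}{\det(1-P)}\le(s/2)^3 .
$$

Let $x$ stay at bounded distance from $o_0$, and let $n\to\infty$. The mass of the part of $\beta_x$ with $j=n$ tends to zero, because $F_n$ leaves every compact set and $s>2$. In the part with $j=0$, the weights are summable and do not depend on $n$, and each point $\rho(\gamma)o_0'$ stays at bounded distance from $o_0'$. Hence, seen from $o_0'$, every limit of the measures $\beta_x$ is nonzero and has no atoms. So $\Phi(x)$ stays at bounded distance from $o_0'$.

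Consequently, the geodesic homotopy from $\Phi|_{F_0}$ to $f_0$ lies in a ball whose volume is at most a finite number $b(S)$, independent of $n$. In the same way, the homotopy from $\Phi|_{F_n}$ to $f_n$ lies in a ball of volume at most $b'(g_{T_n}S)$. The map $\Phi|_{M_n}$, extended by these two homotopies, has degree $\pm1$ over the interior of $K$. Thus
$$
\vol K(X_0,X_{T_n})\le(s/2)^3\vol M_n+b(S)+b'(g_{T_n}S).
$$

Almost surely, the last term is bounded along a set of indices which has a positive density. The gaps in such a set are $o(n)$. By the Lipschitz property, $\limsup V_{\mathit{ren}}(X_0,X_T)/T\le(s/2)^3V$ for $\nu$-almost every $S$. The ratio is uniformly bounded for $T\ge1$, so we may integrate this inequality. It remains to let $s\to2$.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:SL}}

Let $\Delta_{\mathit{Teich}}$ be the Laplacian along Teichm\"uller discs, for the metric of curvature $-4$. Let $W(S)$ be the squared $L^2$-norm, in the metric of curvature $-1$ on $X$, of the harmonic Beltrami differential equivalent to $\bar q/|q|$. This function is bounded. Let $\omega_i$ be a local holomorphic frame of the Hodge bundle. Let $\det\Delta_{\mathit{hyp}}$ be the determinant of the Laplacian of the closed hyperbolic surface $X$, and let $\det\Delta_{\mathit{flat}}(S,S_0)$ be the relative determinant of~\cite[\S3.6]{EKZ}. We use three known identities:
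\begin{align*}
\Delta_{\mathit{Teich}}V_{\mathit{ren}}(X_0,\cdot)&=W&&\text{by \cite{TT,KS}},\\
\Delta_{\mathit{Teich}}\log\frac{\det\Delta_{\mathit{hyp}}}{\det\langle\omega_i,\omega_j\rangle}&=\frac W{3\pi}&&\text{by \cite{ZT}},\\
\Delta_{\mathit{Teich}}\log\frac{\det\Delta_{\mathit{flat}}}{\det\langle\omega_i,\omega_j\rangle}&=4\kappa&&\text{by \cite[Theorem 5]{EKZ}}.
\end{align*}

We first check that $f=\log\det\Delta_{\mathit{flat}}-\log\det\Delta_{\mathit{hyp}}$ is integrable. Let $3r$ be the length of the shortest saddle connection on $S$ or $S_0$. Smooth the cones of both surfaces in discs of radius $r$, using rescaled copies of fixed nonpositively curved caps. By definition, $\det\Delta_{\mathit{flat}}(S,S_0)$ is the ratio of the determinants $\det\Delta_r$ of the two smoothed metrics.

A smoothed metric $g_r$ has curvature $-Cr^{-2}\le K_r\le0$. Write the hyperbolic metric as $e^{2\phi}g_r$. At a maximum of $\phi$ we have $e^{2\phi}\le-K_r$, so $\phi\le C+|\log r|$. The Polyakov formula gives
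$$
\log\frac{\det\Delta_{\mathit{hyp}}}{\det\Delta_r}
=\frac1{12\pi}\int\phi\,\big(|K_r|\,dA_r+dA_{\mathit{hyp}}\big)+O(1)\le C(1+|\log r|).
$$
The left side is also at least $-C$, since the metric of constant curvature maximizes the determinant among conformal metrics of a given area~\cite{OPS}. Applying this to $S$ and to $S_0$, we get $|f|\le C(1+|\log r|)$. This is integrable by~\cite[Lemma~9.1]{EKZ}.

By Green's formula, the mean of a function $u$ over a circle of radius $T$, minus its value at the center, equals
$$
\frac12\int_0^T\tanh t\cdot\big(\text{mean of }\Delta_{\mathit{Teich}}u\text{ over the disc of radius }t\big)\,dt .
$$
Average this identity over the $\SL$-invariant measure $\nu$. For $u=f$ the left side vanishes, and we get $\int W\,d\nu=12\pi\kappa$. For $u=V_{\mathit{ren}}(X_0,\cdot)$ we then get
$$
\int V_{\mathit{ren}}(X_0,X_T)\,d\nu=6\pi\kappa\log\cosh T+O(1).
$$
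By Lemma~\ref{lm:core}, $V=6\pi\kappa$. Comparing \eqref{eq:main} with~\eqref{eq:EKZ}, we obtain the value of the second term.
\qed

\end{document}
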